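# Marginal stability and soft modes in the ground state of vector spin glasses

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the ground state of the fully-connected $m$-component spin glass in a Gaussian random field, for $m\ge3$ and any field below the critical one, zero included. We prove that the distribution of the local fields and the spectrum of the Hessian converge in the thermodynamic limit, and we identify both limits. No replica or cavity assumption is made. The ground state is marginally stable in the whole spin glass phase. For $m\ge4$ the spectrum has a square root edge, as conjectured by Franz, Nicoletti, Parisi and Ricci-Tersenghi. For $m=3$ the same holds up to a factor of order at most $\sqrt{|\log\lambda|}$, which we express through the field distribution. The soft modes do not condense on a small fraction of the sites. The main steps are a proof that the Parisi order parameter has no gaps, and an interpolation that controls the local fields of the exact ground state.

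## I. Introduction

The energy minima of glasses have many more soft modes than those of crystals. In finite dimension the softest ones are quasi-localized, with a density of states proportional to the fourth power of the frequency [1]. In the marginal phases of mean-field models, replica computations give instead a Hessian spectrum that vanishes as $\sqrt\lambda$ [2].

Fully-connected vector spin glasses connect the two situations. Their minima were first studied by Bray and Moore [3]. For $m\ge3$ they have a zero temperature transition at a finite random field [4]. Franz, Nicoletti, Parisi and Ricci-Tersenghi [5] solved the paramagnetic phase and the critical point by the cavity method. They found a pseudo-gap $\lambda^{m-1}$ with localized edge modes, as for deformed Wigner matrices [6], and showed that these modes delocalize at the transition.

Their computation does not extend to the spin glass phase. There they conjectured a square root edge, assuming that the spin glass susceptibility diverges and that small cavity fields are strongly suppressed. Both properties hold in the annealed theory of typical metastable states [3,7], which does not describe the ground state. The Parisi equations of the Heisenberg model have been solved numerically [8].

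On the rigorous side, the free energy of vector spin glasses is given by a variational formula over matrix-valued paths [9]. For Ising spins, Lopatto [10] and Chen [11] recently proved that the support of the Parisi measure is an interval. These results do not determine the Hessian, for three reasons:

- The optimal matrix path need not be isotropic. The analogous symmetry can fail in the Potts glass [12].
- The Ising proofs use properties of a one-dimensional equation.
- The Hessian depends on the local fields, which are nonlinear functions of the disorder and are not given by the usual derivatives of the free energy.

In this paper we solve these three problems and obtain the Hessian spectrum of the true ground state in the whole spin glass phase. Section II states the result and analyses the limiting equations. Section III proves that they describe the ground state. The inequalities on the Parisi equation are derived in the Appendices.

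## II. Analytical solution of the model

### A. The Parisi equations

A configuration is an $N\times m$ matrix $S$ whose rows $S_i$ are unit vectors. We maximize minus the Hamiltonian,

$$\mathcal E(S)=\tfrac12\operatorname{Tr}S^TJS+b\cdot S,\qquad J=\frac{g+g^T}{\sqrt{2N}}.\tag{1}$$

The entries of $g$ and $b$ are independent centered Gaussians, with variances $1$ and $\Delta^2$. This is the model of [5], because the diagonal of $J$ adds a constant to the energy and leaves the Hessian unchanged. Throughout,

$$m\ge3,\qquad n=m-1,\qquad t_*=1/m,\qquad 0\le\Delta<\Delta_c=1/\sqrt{m(m-2)}.$$

Constants $c,C$ may change from line to line. We write $\nabla^2$ for the Laplacian and $D^k$ for the tensor of $k$-th derivatives. Norms of matrices and tensors are Euclidean unless otherwise indicated.

The order parameter is a non-negative, non-decreasing, integrable function $\gamma$ on $[0,t_*)$. The Parisi equation and functional are

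$$\partial_t\Phi+\tfrac12\left(\nabla^2\Phi+\gamma|\nabla\Phi|^2\right)=0,\qquad \Phi(t_*,x)=|x|,\quad x\in\mathbb R^m,\tag{2}$$

$$\mathcal P(\gamma)=\mathbb E\,\Phi(0,b)-\frac m2\int_0^{t_*}t\gamma\,dt .\tag{3}$$

In single-site formulas $b$ denotes one row of the field.

We use the standard properties of (2), whose proofs [13–15] do not depend on the dimension of $x$. The solution is given by the Cole–Hopf formula for step functions $\gamma$, and extends by continuity in $L^1$. It is convex, radial and 1-Lipschitz. Away from $t_*$ its space derivatives are bounded and depend continuously on $\gamma$. It is also the value of a control problem,

$$\Phi(t,x)=\max_a\mathbb E\left[\Big|x+W_{t_*}-W_t+\int_t^{t_*}\gamma a\Big|-\frac12\int_t^{t_*}\gamma|a|^2\right],\tag{4}$$

where $W$ is a Brownian motion and $a$ is adapted. The optimal trajectory obeys

$$dX_t=\gamma V_t\,dt+dW_t,\qquad X_0=b,\qquad V_t=\nabla\Phi(t,X_t),\tag{5}$$

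and $V_t$ is a martingale. The first variation of $\mathcal P$ is $\frac12\int F\,\delta\gamma\,dt$, with $F(t)=\mathbb E|V_t|^2-mt$. Itô's formula gives

$$F'=\mathbb E|D^2\Phi|^2-m,\qquad \frac{d}{dt}\mathbb E\nabla^2\Phi=-\gamma\,\mathbb E|D^2\Phi|^2,\tag{6}$$

with all derivatives evaluated at $(t,X_t)$.

Let $r=|x|$. The matrix $D^2\Phi$ has one radial eigenvalue $v=\partial_r^2\Phi$ and $n$ transverse eigenvalues $u=\partial_r\Phi/r$. For every $\gamma$, $t<t_*$ and $r>0$,

$$0\le v<u\le\frac1r,\qquad \partial_rv\le0,\qquad 1-\partial_r\Phi\le\frac{\sqrt{m(t_*-t)}}r.\tag{7}$$

The first two statements are proved in Appendix B. The last follows from convexity, since (4) gives $\Phi(t,x)\ge r+\frac12\int_t^{t_*}\gamma$ and $\Phi(t,0)\le\sqrt{m(t_*-t)}+\frac12\int_t^{t_*}\gamma$. In particular $V_{t_*}=X_{t_*}/|X_{t_*}|$ and $F(t_*)=0$.

The functional has a minimizer (Appendix A). From now on $\gamma$ denotes a minimizer and $\mathcal P$ the minimum. We call $H=|X_{t_*}|$ the cavity field and $P(H)$ its density. We define

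$$G_0=\frac nm\,\mathbb E\frac1H,\qquad A=\frac nm\,\mathbb E\frac1{H^2},\qquad B(h)=\frac nm\int_h^\infty\frac{P(H)}{H^3}\,dH .$$

The quantity $1-A$ is the replicon eigenvalue [3,5].

### B. The Hessian

At a stationary point $(JS+b)_i=\mu_iS_i$, which defines the local fields $\mu_i$. The Hessian of the Hamiltonian acts on the $Nn$ tangent directions and has blocks

$$M_{ij}=(\mu_i\delta_{ij}-J_{ij})P_iP_j,\qquad P_i=I-S_iS_i^T .$$

Our main result is the following.

**Theorem.** *Let $m\ge3$ and $0\le\Delta<\Delta_c$. Let $S$ be a ground state, or any stationary point whose energy is within $o(N)$ of the ground state energy. Limits for $N\to\infty$ are in probability.*

*(a) We have $\mathcal E(S)/N\to\mathcal P$. The empirical law of the pairs $(\mu_i,S_i)$ converges to the law of $(G_0+H,V_{t_*})$.*

*(b) The empirical spectrum of $M$ converges to the density $\rho(\lambda)=\frac m{\pi n}\operatorname{Im}G(\lambda+i0)$, where $G$ is the solution with positive imaginary part of*

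$$G(\lambda)=\frac nm\int\frac{P(H)\,dH}{H+G_0-\lambda-G(\lambda)}.\tag{8}$$

*(c) The replicon vanishes, $A=1$, and $P(H)\le CH^{m-1}$. As $\lambda\downarrow0$,*

$$\rho(\lambda)=\frac{m}{\pi(m-1)}\sqrt{\frac{\lambda}{B(\sqrt\lambda)}}\;(1+o(1)).\tag{9}$$

*For $m\ge4$, $B(0)$ is finite. For $m=3$, $c\le B(h)\le C\log(1/h)$ at small $h$.*

*(d) Fix a small $\lambda>0$ and $\alpha\in(0,1)$. With probability tending to one, the normalized eigenvectors with eigenvalue below $\lambda$ have average squared norm at most $C\alpha^{1-2/m}$ on every set of at most $\alpha N$ sites. The constant does not depend on $\lambda$ or $\alpha$.*

In the rest of this section we prove (c), and deduce (d) from the resolvent estimate of Sec. III E. Parts (a) and (b) are proved in Sec. III.

### C. The spin glass phase

The density $p$ of $X_t$ solves

$$\partial_tp=\tfrac12\nabla^2p-\gamma\nabla\Phi\cdot\nabla p-\gamma(\nabla^2\Phi)p .$$

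Since $\nabla^2\Phi\ge0$, its supremum does not increase with time. Thus $p\le C$ on $[t_*/2,t_*]$, and $P(H)\le CH^{m-1}$.

By (7), $|D^2\Phi|^2=v^2+nu^2$ is bounded by $m/r^2$, which is locally integrable. As $t\to t_*$ it converges to $n/r^2$, uniformly away from the origin. Here we use that $v$ decreases, so that $v(r)\le\frac2r[1-\partial_r\Phi(r/2)]$. Hence, for any order parameter,

$$\lim_{t\to t_*}F'(t)=m(A-1),\qquad \lim_{t\to t_*}\mathbb E\nabla^2\Phi=mG_0 .\tag{10}$$

Set $f(t)=\int_t^{t_*}F$. Minimality of $\gamma$ gives $f\ge0$, with $f=0$ on the support of $d\gamma$. Therefore $F=0$ on the support as well. At $t=0$ this uses $F(0)\ge0$.

The support is not empty. For $\gamma=0$ one would have $A=(m-1)/[(m-2)(1+m\Delta^2)]>1$, and (10) would make $f$ negative near $t_*$.

The central inequality, derived in Appendix C, is

$$F'''>0\quad\text{on every open interval where $\gamma$ is constant.}\tag{11}$$

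Let $t_0$ be the lowest point of the support, and suppose that the support has a gap $(t_1,t_2)$ with $t_0\le t_1<t_2\le t_*$. Then $f$ has a double zero at both ends. By Rolle's theorem, for $t$ in the gap there is a point $t'$ of the gap such that

$$f(t)=-\frac{F'''(t')}{24}(t-t_1)^2(t-t_2)^2<0 .$$

This is a contradiction. The support is thus the whole of $[t_0,t_*)$, and

$$\mathbb E|V_t|^2=mt,\qquad \mathbb E|D^2\Phi|^2=m\qquad(t_0\le t<t_*).\tag{12}$$

With (10) this gives $A=1$.

On $[0,t_0)$ we have $F''=\mathbb E|D^3\Phi|^2>0$. Since $F(t_0)=F'(t_0)=0$, it follows that $F>0$ there.

We shall also need two identities. Put $\Gamma=m\int t\gamma\,dt$. Itô's formula for $\Phi$ gives $\mathbb EH=\mathcal P+\Gamma$. Writing $H=V_{t_*}\cdot X_{t_*}$ gives $\mathbb EH=\mathbb E\,V_{t_*}\cdot(b+W_{t_*})+\Gamma$. Finally (6), (10) and (12) give $\mathbb E\,V_{t_*}\cdot W_{t_*}=\int\mathbb E\nabla^2\Phi\,dt=G_0+\Gamma$. Therefore

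$$\mathcal P=\mathbb E\,V_{t_*}\cdot(b+W_{t_*}),\qquad 2\mathcal P-\mathbb E\,b\cdot V_{t_*}=G_0+\mathbb EH.\tag{13}$$

### D. The lower edge of the Hessian spectrum

Equation (8) describes a free convolution with a semicircle law. For $\operatorname{Im}\lambda>0$ it has a unique solution in the upper half-plane, which extends continuously to the real axis [16]. As in [5], we set $x=G_0-G-\lambda$. Using $A=1$, the equation becomes

$$\lambda=-x^2\mathcal B(x),\qquad \mathcal B(x)=\frac nm\int\frac{P(H)\,dH}{H^2(H+x)}.\tag{14}$$

Let $\omega=\sqrt{\lambda/B(\sqrt\lambda)}$. We claim that $\mathcal B(x)/B(\sqrt\lambda)\to1$ uniformly on the disc $|x/\omega+i|\le\frac12$. If $B(0)<\infty$, this follows by dominated convergence. Otherwise $m=3$, and the bound $P(H)\le CH^2$ gives

$$|\mathcal B(x)-B(\omega)|\le C,\qquad |B(\omega)-B(\sqrt\lambda)|\le C\log B(\sqrt\lambda).$$

This proves the claim in both cases.

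By Hurwitz's theorem, (14) has a simple root $x=-i\omega(1+o(1))$. The root continues analytically to $\operatorname{Im}\lambda>0$, so by uniqueness it is the required solution. This proves (9). The bounds on $B$ follow from $P(H)\le CH^{m-1}$.

The square root does not rely on the strong suppression of small fields expected in [5]. For $m\ge5$ it is easy to see that this suppression does not occur. The condition $F''=0$ reads

$$\gamma=\frac{\mathbb E|D^3\Phi|^2}{2\,\mathbb E\operatorname{Tr}(D^2\Phi)^3}.$$

The denominator is at least $2m$, by (12) and Jensen's inequality. Appendix B gives $|D^3\Phi|\le C/r^2$, so the numerator is bounded. The drift in (5) is then bounded, and $P(H)\ge cH^{m-1}$ at small $H$.

### E. Absence of localization at the lower edge

Take sets $\mathcal S$ of at most $\alpha N$ sites. By (a), along a subsequence the measure $N^{-1}\sum_{i\in\mathcal S}\delta_{\mu_i-G_0}$ converges to a density $P_{\mathcal S}\le P$ of mass at most $\alpha$. By Eq. (23) below, the spectral measure weighted by the squared norm on $\mathcal S$ has limiting density

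$$\rho(\lambda)\,\frac nm\int\frac{P_{\mathcal S}(H)\,dH}{|H+x(\lambda)|^2}.$$

For small $\lambda$, $x$ is almost imaginary, so $|H+x|\ge H/2$. Splitting the integral at $H=\alpha^{1/m}$ bounds it by $C\alpha^{1-2/m}$. Moreover $\rho$ vanishes for $\lambda<0$, since the ground state Hessian is non-negative. This proves (d).

## III. The ground state at large N

We bound the energy from above by interpolation, and from below by an explicit construction. We then perturb the interpolation to obtain the local fields.

### A. The interpolation

We use Guerra's interpolation [17,9], in a form that allows a nonlinear dependence on the disorder.

Let $Q$ be a non-negative diagonal matrix of trace one, with decreasing entries $Q_a$. Let

$$\Sigma_\delta(Q)=\{S:\ |S^TS/N-Q|\le\delta\}.$$

Choose a net $\mathcal N\subset\Sigma_\delta(Q)$ of mesh $\delta\sqrt N$, with $\log|\mathcal N|\le CN\log(1/\delta)$. Put $\beta=1/\delta$. For a smooth energy $E(S;g,h)$, where $h\in\mathbb R^{N\times m}$, define

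$$U(g,h)=\beta^{-1}\log\sum_{S\in\mathcal N}e^{\beta E}.$$

For the energies used below, $U/N$ differs from the maximum of $E/N$ on $\Sigma_\delta(Q)$ by $o_\delta(1)$ in expectation. These maxima are $C\sqrt N$-Lipschitz in the Gaussian disorder, so they concentrate.

We extend $\gamma$ by zero to $t\in[-\Delta^2,0)$, so that $\Phi(-\Delta^2,0)=\mathbb E\Phi(0,b)$. Define

$$c_a(t)=(\Delta^2+Q_a-\ell(t))_+,\qquad q_a(t)=(c_a(t)-\Delta^2)_+,$$

where $\ell(t)$ is fixed by $\sum_ac_a=m(t+\Delta^2)$. Let $k(t)$ be the number of positive $c_a$. It is non-decreasing, and $\dot c_a=m/k$ for $a\le k$. We set $\tilde\gamma=\min(\beta,k\gamma/m)$, which is also non-decreasing.

For $s\in[0,1]$, give the entries of $g$ variance $s$, and solve

$$\partial_t\Psi+\frac12\sum_a(\dot c_a-s\dot q_a)\left(\nabla_a^2\Psi+\tilde\gamma|\nabla_a\Psi|^2\right)=0,\qquad\Psi(t_*)=U .$$

Here $\nabla_a$ acts on column $a$ of $h$. Let $\psi(s)=N^{-1}\mathbb E\Psi(-\Delta^2,h=0)$. Dropping the quadratic term at $s=1$ gives $\psi(1)\ge N^{-1}\mathbb EU(g,b)$.

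Let $Y$ be the optimal trajectory for $\Psi$. Take two copies that coincide up to time $t$ and evolve independently afterwards. At their endpoints $Y^1,Y^2$, draw $S^1,S^2$ with weights $e^{\beta E}$. We denote the full expectation by $\langle\cdot\rangle_t$. We also set

$$\nu=d\tilde\gamma+(\beta-\tilde\gamma(t_*))\delta_{t_*},$$

a measure of total mass $\beta$.

For a derivative $\partial$ with respect to an entry of $g$ or $h$, the process $\partial\Psi(t,Y_t)$ is a martingale. Itô's formula gives $d\,\mathbb E\partial^2\Psi=-\tilde\gamma\,d\,\mathbb E(\partial\Psi)^2$. Integrating from $t$ to $t_*$, we obtain

$$\mathbb E\left[\partial^2\Psi+\tilde\gamma(\partial\Psi)^2\right](t)=\left\langle\partial^2E+\beta(\partial E)^2\right\rangle-\int_{(t,t_*]}\langle\partial E^1\,\partial E^2\rangle_{t'}\,\nu(dt').\tag{15}$$

We insert this in

$$2N\psi'=\mathbb E\nabla_g^2\Psi(-\Delta^2,0)-\sum_a\int\dot q_a\,\mathbb E\left[\nabla_a^2\Psi+\tilde\gamma|\nabla_a\Psi|^2\right]dt .$$

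The result is

$$2\psi'=-\int\tilde\gamma\,q\cdot\dot q\,dt+\frac1N\Big\langle\nabla_g^2E-\sum_aQ_a\nabla_a^2E\Big\rangle+\int\langle K^{11}_{t_*}-K^{12}_t\rangle_t\,\nu(dt),\tag{16}$$

where

$$K_t^{12}=\frac1N\Big[\nabla_gE^1\cdot\nabla_gE^2-\sum_aq_a(t)\nabla_aE^1\cdot\nabla_aE^2\Big]+\frac12|q(t)|^2 .$$

### B. Upper bound and isotropy

Take first $E=\frac12\operatorname{Tr}S^TJS+h\cdot S$. The second derivatives in (16) vanish, and

$$K_t^{12}=\tfrac12\left|S^{1T}S^2/N-\operatorname{diag}q(t)\right|^2 .$$

The last term of (16) is therefore at most $\beta\delta^2/2=\delta/2$. For the first term we note that

$$\frac km\gamma\,q\cdot\dot q=\gamma\sum_aq_a\ge mt\gamma .$$

At $s=0$ we have $U\le\sum_i|h_i|+No_\delta(1)$, and the equation factorizes over the sites. A single-site trajectory starts at the origin, so at time $t$ it lies in the span of the first $k(t)$ axes. On that subspace the solution of (2) satisfies

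$$\partial_t\Phi+\frac m{2k}\sum_{a\le k}\Big[\partial_a^2\Phi+\frac km\gamma(\partial_a\Phi)^2\Big]=-\frac12\Big(\frac mk-1\Big)(u-v).$$

By (7) the right side is non-positive, and it is negative when $k<m$. Applying Itô's formula to $\Phi$ along the optimal trajectory, we get

$$\limsup_{\delta\to0}\ \limsup_{N\to\infty}\ \frac1N\mathbb E\max_{\Sigma_\delta(Q)}\mathcal E\le\mathcal P.\tag{17}$$

The inequality is strict unless $Q=I/m$.

By rotation invariance, (17) also holds for non-diagonal $Q$. Compactness and concentration then give $\max\mathcal E/N\le\mathcal P+o(1)$. They also show that any configuration with $\mathcal E/N\to\mathcal P$ has $S^TS/N\to I/m$. The upper bound did not use the minimality of $\gamma$, so it holds with the same $\gamma$ at any field strength.

### C. Lower bound

Because of (12), we can adapt the incremental message passing of Montanari [18,15]. As in [19], it is preceded by Bolthausen's iteration [20].

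We use the state evolution theorem for vector-valued iterates [21], with dependence on all earlier iterates as in [18]. Let $\zeta,\zeta'$ be auxiliary standard Gaussian vectors, and let $f_k$ be Lipschitz maps to $\mathbb R^m$. Define

$$V^k=f_k(b,\zeta,\zeta',Z^1,\dots,Z^k),\qquad \mathbb EZ^{j+1}(Z^{k+1})^T=\mathbb EV^j(V^k)^T,$$

where the $Z^k$ are centered, jointly Gaussian and independent of $(b,\zeta,\zeta')$. At finite $N$, apply $f_k$ row by row to obtain $\hat V^k$, and set

$$\hat Z_i^{k+1}=(J\hat V^k)_i-\sum_{j=1}^k\mathbb E[\partial f_k/\partial Z^j]\,\hat V_i^{j-1}.$$

The theorem states that the joint empirical law of the rows converges, with its second moments, to that of the variables above. Gaussian integration by parts then gives

$$\mathcal E(\hat V^k)/N\to\mathbb E\,V^k\cdot(b+Z^{k+1}).\tag{18}$$

All our choices are rotation covariant, so all covariances are multiples of the identity.

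In the first stage we take $V^0=\sqrt{t_0}\,\zeta$ and $V^k=\nabla\Phi(t_0,b+Z^k)$ for $1\le k\le K$. Each $Z^k$ has variance $t_0$, because $F(t_0)=0$. The covariance of consecutive $Z^k$ starts at zero and evolves by the increasing map $t\mapsto t+F(t)/m$. Since $F>0$ on $[0,t_0)$, it tends to $t_0$. Hence $Z^{K+1}-Z^K\to0$ in $L^2$ as $K\to\infty$.

In the second stage we fix a step $\delta$. We start from $V^{K+1}=V^K+\sqrt\delta\,\zeta'$ and $X^{K+1}=b+Z^{K+1}$. For $k>K$, with $t_k=t_0+(k-K-1)\delta$, we set

$$X^{k+1}=X^k+\delta\,\gamma(t_k)\nabla\Phi(t_k,X^k)+Z^{k+1}-Z^k,$$

$$V^{k+1}=V^k+\vartheta_k\,D^2\Phi(t_k,X^k)\frac{Z^{k+1}-Z^k}{\max(1,|Z^{k+1}-Z^k|)} .$$

The constant $\vartheta_k>0$ is chosen so that the increment of $V$ has covariance $\delta I$.

By induction, each increment of $V$ is orthogonal to all earlier $V^j$. The increments of $Z$ are therefore independent of the past and have covariance $\delta I$. Thus $X^k$ is the Euler scheme for (5). By (12), $\vartheta_k\to1$ as $\delta\to0$, uniformly up to any time $t<t_*$. Since $dV_t=D^2\Phi\,dW_t$, the limit in (18) tends to $\mathbb E\,V_t\cdot(b+W_t)$.

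As $t\to t_*$, $|V_t|\to1$ in $L^2$. Normalizing the rows of $\hat V^k$ then changes the energy per spin by a vanishing amount. By (13), the energy tends to $\mathcal P$.

We conclude that the configurations of the Theorem satisfy

$$\frac{\mathcal E(S)}N\to\mathcal P,\qquad \frac{S^TS}N\to\frac Im,\qquad \frac{b\cdot S}N\to\mathbb E\,b\cdot V_{t_*}.\tag{19}$$

For the last limit, apply the upper bound with field $(1\pm\eta)b$, subtract $\mathcal E(S)$, divide by $\eta$ and let $\eta\to0$.

### D. The local fields

Let $\Pi_S$ be the projector of $\mathbb R^N$ orthogonal to the $m$ columns of $S$. For a smooth function $\varphi$ of compact support, put

$$O=\sum_i\varphi\big([\Pi_S(JS+h)]_i,\,S_i\big),\qquad \bar\varphi=\mathbb E\,\varphi\big((H-\mathbb EH)V_{t_*},\,V_{t_*}\big).$$

We apply (16) with $Q=I/m$ and $E=\frac12\operatorname{Tr}S^TJS+h\cdot S+\eta O$, for small $\eta>0$. The role of the projector is to make the error quadratic in $\eta$. Constants in this subsection do not depend on $\delta$, $\eta$ or $s$.

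Let $\xi=\nabla_hO$ and $\tilde S=S+\eta\xi$. Then $|\xi|^2\le CN$, $S^T\xi=0$, and

$$\nabla_hE=\tilde S,\qquad \nabla_gE=\frac{\tilde S\tilde S^T-\eta^2\xi\xi^T}{\sqrt{2N}} .$$

For $g$ of unit variance, $\Pi_SJS$ has covariance $\Pi_S\otimes S^TS/N$. The second term of (16) is therefore $O(\eta\delta)$.

We turn to the third term. Define

$$\tilde R^{12}=\frac{\tilde S^{1T}\tilde S^2}N,\qquad \mathsf d^2=\frac{|S^1-S^2|^2+|\xi^1-\xi^2|^2}N .$$

The quantity $K_t^{12}$ equals $\frac12|\tilde R^{12}-tI|^2$ plus $\eta^2$ times a symmetric bilinear form in the pairs $(\tilde S\tilde S^T/N,\xi\xi^T/N)$ of the two replicas. That form contributes at most $C\eta^2\mathsf d^2$ to $\frac12(K^{11}+K^{22})-K^{12}$.

Since $S^T\xi=0$, the matrices $e_j=\tilde R^{jj}-t_*I$ satisfy

$$|e_j|\le\delta+C\eta^2,\qquad |e_1-e_2|\le2\delta+C\eta^2\mathsf d .$$

The symmetric part of $\tilde R^{12}-tI$ is $\frac12(e_1+e_2)+(t_*-t)I+O(\mathsf d^2)$. Expanding its square, we find

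$$\tfrac12(K_{t_*}^{11}+K_{t_*}^{22})-K_t^{12}\le C(\delta+\eta^2)(\mathsf d^2+t_*-t)+C\delta^2.\tag{20}$$

We must integrate (20) against $\nu$. We have $\int(t_*-t)\,d\nu\le\int\gamma\le C$ and $\delta^2\int d\nu=\delta$, so only $\mathsf d^2$ needs an estimate.

The drift of $Y$ has norm at most $C\gamma\sqrt N$. Thus, apart from an event of exponentially small probability, $\|J\|_{\rm op}\le3$ and $|Y^j|^2\le CN$. Under these bounds,

$$|\xi^1-\xi^2|\le C|S^1-S^2|+C|Y^1-Y^2| .$$

Let $\mathcal D(t)=\langle|\tilde S^1-\tilde S^2|^2\rangle_t/N$. The gradient $\nabla_h\Psi$ in the drift is a conditional expectation of $\tilde S$. Jensen's inequality and $\int\gamma<\infty$ give

$$\langle|Y^1-Y^2|^2\rangle_t\le CN\,[t_*-t+\mathcal D(t)].$$

For small $\eta$ it follows that $\langle\mathsf d^2\rangle_t\le C[t_*-t+\mathcal D(t)]+o(1)$.

For $0\le t\le t_*/2$, summing (15) over the entries of $h$ gives

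$$\int\mathcal D\,d\nu\le C+\frac2N\,\mathbb E\nabla_h^2\Psi(t).$$

The Itô isometry for the martingale $\nabla_h\Psi$ gives $(1-s)\int_0^{t_*}\mathbb E|D_h^2\Psi|^2dt\le CN$. Averaging over $t\le t_*/2$ and using the Cauchy–Schwarz inequality, we get $\int\mathcal D\,d\nu\le C/\sqrt{1-s}$. This is integrable in $s$. Therefore, for $N\to\infty$,

$$\psi(1)\le\psi(0)-\frac m2\int t\gamma\,dt+C\eta^2+o_\delta(1).\tag{21}$$

It remains to bound $\psi(0)$. Let $\tilde\Phi\le\Phi$ solve (2) with $\tilde\gamma$, and let $S$ maximize $E$ at the endpoint of $Y$. The control representation of $\Psi$, combined with Itô's formula for $\sum_i\tilde\Phi(t,Y_i)$, gives

$$\psi(0)\le\mathbb E\Phi(0,b)-\mathcal R+\eta\,\mathbb EO/N+o_\delta(1),$$

where

$$\mathcal R=\frac1N\sum_i\mathbb E\Big[\big(|Y_i|-Y_i\cdot S_i\big)_{t=t_*}+\frac12\int\tilde\gamma\,|\nabla_{h_i}\Psi-\nabla\tilde\Phi(t,Y_i)|^2dt\Big].$$

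If $\mathcal R\ge2\eta\sup|\varphi|$, then $\eta\,\mathbb EO/N-\mathcal R\le\eta\bar\varphi$.

Otherwise $\mathcal R=O(\eta)$. We couple the rows $Y_i$ to independent copies $X_i$ of (5), with order parameter $\tilde\gamma$ and the same noise. Gronwall's inequality up to a time $t<t_*$, and the bound on the drifts afterwards, give at the final time

$$\frac1N\mathbb E|Y-X|^2\le C_t\,\eta+C\Big(\int_t^{t_*}\gamma\Big)^2 .$$

So $Y$ approaches $X$ as $\eta\to0$. The first term of $\mathcal R$ then forces $S_i$ to approach $X_i/|X_i|$ in mean square. By the law of large numbers, $[\Pi_SY]_i$ approaches $(|X_i|-\mathbb EH)S_i$. Hence $\mathbb EO/N\to\bar\varphi$ as $N\to\infty$, $\delta\to0$ and $\eta\to0$, in this order.

In both cases (21) gives, at $h=b$,

$$\limsup_{\delta\to0}\ \limsup_{N\to\infty}\ \frac1N\mathbb E\max_{\Sigma_\delta(I/m)}(\mathcal E+\eta O)\le\mathcal P+\eta\bar\varphi+o(\eta).\tag{22}$$

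Now let $S$ be a configuration of the Theorem. By (19), (22) and concentration, applied to $\varphi$ and to $-\varphi$, we get $O(S)/N\to\bar\varphi$.

At a stationary point, $[\Pi_S(JS+b)]_i=\mu_iS_i-\Lambda^TS_i$, where $\Lambda=(S^TS)^{-1}S^T(JS+b)$ is a bounded $m\times m$ matrix. In the limiting law this vector is parallel to $S_i$, and $S_i$ is uniform on the sphere. Hence $\Lambda$ is asymptotically a multiple of the identity. By (19) and (13), the multiple is

$$\frac1N\sum_i\mu_i=\frac{2\mathcal E(S)-b\cdot S}N\to G_0+\mathbb EH .$$

This proves (a).

### E. The spectrum

The configuration $S$ and the fields $\mu_i$ depend on $J$. We remove this dependence by an estimate that is uniform in both, as in [22,23].

Fix deterministic $(S,\mu)$ and $\operatorname{Im}\lambda\ge3$. Let $R_{ij}$ be the blocks of $(M-\lambda)^{-1}$, extended by zero along the spins, and let $\mathcal G=N^{-1}\sum_j\mathbb ER_{jj}$. Normalized sums of diagonal blocks are $C/N$-Lipschitz in $g$. They therefore deviate from their means by a fixed amount with probability at most $e^{-cN^2}$. Gaussian integration by parts gives

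$$(\mu_i-\lambda-P_i\mathcal G)\,\mathbb ER_{ii}=P_i+O(1/N).$$

Solving for $\mathbb ER_{ii}$ and averaging over $i$ defines a contraction on $\|\mathcal G\|_{\rm op}\le1$. This contraction depends continuously on the empirical law of $(\mu_i,S_i)$. In the law of part (a), the direction is uniform and independent of $H$, so the fixed point is $G(\lambda)I$.

The same estimates hold simultaneously for all $S$, all $|\mu|^2\le CN$ and all sets of sites. Indeed, when $\|J\|_{\rm op}\le3$, the matrix with blocks $\mu_i\delta_{ij}I-J_{ij}P_iP_j$ is a Lipschitz function of $(S,\mu)$. A net of $e^{CN}$ points and a union bound over the $2^N$ sets then suffice. In particular, for the configurations of the Theorem,

$$\max_{\mathcal S\subset\{1,\dots,N\}}\ \frac1N\left|\sum_{i\in\mathcal S}\left(\operatorname{Tr}R_{ii}-\frac n{\mu_i-\lambda-G(\lambda)}\right)\right|\to0.\tag{23}$$

Convergence of Stieltjes transforms on an open set determines the limiting measures. Taking all sites proves (b), and general sets give the input used in Sec. II E. The Theorem is proved.

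## IV. Discussion

We have shown that, below the critical field, the Parisi solution gives the local fields and the Hessian spectrum of the exact ground state. The marginality assumed in [5] holds in the whole phase, and the conjectured square root edge follows for $m\ge4$.

The delocalization found in [5] at the critical point persists below it, in the following sense. In the paramagnet, the softest modes place a weight $1-A$ on a vanishing fraction of the sites. In the spin glass phase $A=1$, and no weight condenses.

As a by-product, Sec. III C gives an algorithm that reaches the ground state energy per spin, to any fixed accuracy, with a bounded number of multiplications by $J$.

Our statements take $N\to\infty$ before $\lambda\to0$, so they do not describe the individual lowest eigenvalues and eigenvectors. For $m=3$ we have only bounded the function $B$ in (9). The XY model is not covered.

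## Appendix A: Existence of the minimizer

The order parameters bounded by $L$ form a compact set in $L^1$. Let $\gamma_L$ minimize $\mathcal P$ on this set. Mass of $d\gamma_L$ can be moved freely, so $F=0$ at its support points in $(0,t_*)$.

By (4), $\mathcal P(\gamma)\ge\frac m2\int(t_*-t)\gamma\,dt$, and hence $\gamma_L(t_*/2)\le C$. Integrating (6) by parts gives

$$m\int_{t_*/2}^{t_*}\gamma_L\le\left[\mathbb E\nabla^2\Phi+\gamma_LF\right]_{t=t_*/2}.$$

The drift in (5) points outwards, so $|X_t|$ dominates a Bessel process. Thus $\mathbb E|X_t|^{-1}\le C$ for $t\ge t_*/2$, uniformly in the order parameter. By (7), the $\gamma_L$ are then bounded in $L^1$. Being monotone, they converge almost everywhere along a subsequence to an integrable $\gamma$.

Equation (7) also gives $|F|\le C\sqrt{t_*-t}$ for every order parameter. Therefore

$$|\mathcal P(\gamma)-\mathcal P(\gamma_L)|\le C\int\sqrt{t_*-t}\,|\gamma-\gamma_L|\,dt\to0,$$

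and $\gamma$ is a minimizer.

## Appendix B: Analytic derivation of the shape inequalities

Primes on functions of $r$ denote radial derivatives, and $\tau=t_*-t$. We define

$$w=-\frac{u'}r=\frac{u-v}{r^2},\qquad j=-\frac{v'}r,\qquad \sigma=\frac vu,\qquad\theta=1-\sigma,\qquad y=\frac jw .$$

We prove that, for any non-negative order parameter,

$$w>0,\qquad0\le\sigma\le1,\qquad0\le y\le\bar y(\sigma)=\sigma(4.1-1.1\sigma).\tag{B1}$$

We first take a step function $\gamma$ and the smooth final condition $\sqrt{\epsilon^2+r^2}$. Expanding the Cole–Hopf formula at large $r$ gives a series in $1/r$, uniform in $\tau$, which can be differentiated term by term:

$$\Phi=r+\frac12\int_t^{t_*}\gamma+\frac{\epsilon^2+n\tau}{2r}+O(r^{-2}).\tag{B2}$$

This provides the boundary conditions at infinity for the maximum principles below.

Let

$$\mathcal L=\partial_\tau-\tfrac12\partial_r^2-\Big(\frac{m+1}{2r}+\gamma\Phi'\Big)\partial_r .$$

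Differentiating (2), and using $rw'=j-3w$, we find

$$\mathcal Lw=\frac{w'}r+\gamma(3u+v)w,\qquad \mathcal Lj=\frac{n(3w-j)}{r^2}+\gamma(u+3v)j,\qquad \mathcal Lv=j+nw+\gamma v^2 .$$

At the origin $j=3w$. The maximum principle gives in turn $w>0$, $j\ge0$ and $v>0$.

Now set $\kappa=y/\sigma$ and $\Omega=(j+nw)/v$. The definitions imply

$$r\sigma'=-\theta\sigma(\kappa-1),\qquad ry'=(n+y)\Big(3-\kappa+\frac{r\Omega'}\Omega\Big).\tag{B3}$$

We establish two implications.

*If $\kappa\le9/2$ up to some time, then $\Omega'\le0$ up to that time.* The equations above give

$$\mathcal L\Omega=\frac{v'}v\Omega'-\Omega^2+\gamma\,\Omega\,\Xi,\qquad \Xi=3u-\frac{2(u-v)y}{n+y}.$$

By (B3),

$$r\Xi'=-\frac{\theta u}{n+y}\Big[n(9-2\kappa)+y+2y^2+2n\frac{r\Omega'}\Omega\Big].$$

So $\Omega'$ solves a linear parabolic equation with a non-positive source and a zeroth-order coefficient bounded above. It vanishes at $r=0$ and at infinity. Initially $\Omega=3u^2+n/\epsilon^2$, which is decreasing. The maximum principle proves the implication.

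*If $\Omega'\le0$ at some time, then $\kappa\le\bar\kappa=4.1-1.1\sigma$ at that time.* By (B3),

$$r(\kappa-\bar\kappa)'\le\Big(\kappa+\frac n\sigma\Big)(3-\kappa)+\theta(\kappa-1)(\kappa-1.1\sigma).$$

The right side is a concave quadratic in $\kappa$, positive at $\kappa=3$. At $\kappa=\bar\kappa$ it equals

$$\frac\theta\sigma\left(8.2\sigma-10.12\sigma^2+2.42\sigma^3-1.1n\right)\le\frac\theta\sigma\left(8.2\sigma-7.7\sigma^2-2.2\right)<0 .$$

Thus $\kappa-\bar\kappa$ decreases in $r$ wherever it is positive. It vanishes at $r=0$, so it is never positive.

Initially $\kappa=3$. By (B2), $\kappa$ is jointly continuous up to $r=\infty$. Since $4.1<9/2$, the two implications propagate $\kappa\le\bar\kappa$ to all times.

The non-strict inequalities pass to the limit $\epsilon\to0$ and to general $\gamma$. In the limit $w$ is non-increasing, because $\bar y\le3$. If it vanished somewhere, $u$ would be constant at large $r$, contradicting $\Phi'\to1$. This proves (B1), and with it the first two statements of (7). It also gives $|D^3\Phi|^2=(y^2+3n)u'^2\le C/r^4$.

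## Appendix C: Analytic derivation of the absence of gaps

We prove (11). The use of $F'''$, of shape inequalities and of the weighted density $pe^{-\gamma\Phi}$ follows the strategy of [10,11] for Ising spins. The inequalities themselves are specific to $m\ge3$.

Where $\gamma$ is constant, two further applications of Itô's formula to (6) give $F'''=\mathbb E\,\mathcal I$, with

$$\mathcal I=|D^4\Phi|^2-12\gamma\sum_{abcd}\Phi_{ab}\Phi_{acd}\Phi_{bcd}+6\gamma^2\operatorname{Tr}(D^2\Phi)^4 .$$

For a radial function,

$$|D^4\Phi|^2=v''^2+6nu''^2+3n(n+2)w^2,\qquad \sum\Phi_{ab}\Phi_{acd}\Phi_{bcd}=vv'^2+n(v+2u)u'^2 .$$

We have $u''=(2-y)w$, $u'^2=\theta uw$ and $v'=yu'$. Setting $z=\gamma u^2/w\ge0$ and dropping $v''^2$, we obtain

$$\frac{\mathcal I}{w^2}\ge6n(2-y)^2+3n(n+2)-12z\left[\theta\sigma y^2+n(2-\sigma-\sigma^2)\right]+6z^2(n+\sigma^4).\tag{C1}$$

**The case $m\ge4$.** Here $n\ge3$, and minimizing over $z$ gives

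$$\frac{\mathcal I}{6nw^2}\ge(2-y)^2+\frac52-\mathsf a^2,\qquad \mathsf a=2-\sigma-\sigma^2+\frac{\theta\sigma y^2}3\ge0 .$$

We have $\theta\sigma\bar\kappa^2\le3.77$. Indeed, it is at most $0.16\cdot4.1^2$ for $\sigma\le0.2$, and at most $3.88^2/4$ otherwise. By (B1),

$$\mathsf a+0.24y\le2-\sigma^2\left(1.264-\theta\sigma\bar\kappa^2/3\right)\le2 .$$

Hence $\mathcal I/(6nw^2)\ge2.5-3.04y+0.9424y^2$. This quadratic has negative discriminant, so $\mathcal I>0$ pointwise.

**The case $m=3$.** The right side of (C1) can now be negative, and we add an integration by parts.

The function $pe^{-\gamma\Phi}$ is radial and non-increasing. For step functions $\gamma$, it solves the heat equation between jumps. At a jump of size $\delta\gamma$ it is multiplied by the decreasing function $e^{-\delta\gamma\,\Phi}$. Both operations preserve radial monotonicity, and the general case follows by approximation.

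It follows that, for any $\phi(r)\ge0$ bounded together with its derivative,

$$\mathbb E\,\mathcal J\ge0,\qquad \mathcal J=\phi'+\Big(\frac2r+\gamma\Phi'\Big)\phi .$$

We choose $\phi=\gamma rw(5v-u)^2$, for which

$$\frac{\mathcal J}{w^2}=z(5\sigma-1)\left[(15\sigma-11)y+2\theta\right]+z^2\theta(5\sigma-1)^2 .$$

Subtracting this from (C1) with $n=2$ gives

$$\frac{\mathcal I-\mathcal J}{w^2}\ge\frac13\left[6(2-y)-(5-8\sigma)z\right]^2+24-\mathsf bz+\frac{\mathsf c}3z^2,$$

where

$$\mathsf b=6+52\sigma-34\sigma^2+(31-102\sigma+75\sigma^2)y+12\theta\sigma y^2,$$

$$\mathsf c=8+113\sigma-169\sigma^2+75\sigma^3+18\sigma^4 .$$

It suffices to show $\mathsf b<\sqrt{32\mathsf c}$. Since $\mathsf b$ is convex in $y$, we only need the endpoints $y=0$ and $y=\bar y$. At $y=\bar y$,

$$\mathsf b=6+179.1\sigma-486.3\sigma^2+621.42\sigma^3-392.46\sigma^4+122.76\sigma^5-14.52\sigma^6 .$$

We expand this polynomial and $\mathsf c$ in the Bernstein basis of degree six on two intervals. In the table the coefficients $\mathsf b_k$ are rounded up and the coefficients $\mathsf c_k$ are rounded down.

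| Interval | $k$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|---|
| $[0,\,0.3]$ | $\mathsf b_k$ | 6.0 | 15.0 | 21.0 | 25.0 | 27.5 | 29.0 | 29.9 |
| $[0,\,0.3]$ | $\mathsf c_k$ | 8.0 | 13.6 | 18.2 | 22.0 | 24.9 | 27.1 | 28.8 |
| $[0.3,\,1]$ | $\mathsf b_k$ | 29.9 | 31.9 | 30.5 | 29.8 | 30.7 | 32.8 | 36.0 |
| $[0.3,\,1]$ | $\mathsf c_k$ | 28.8 | 32.8 | 33.7 | 33.3 | 33.5 | 36.6 | 45.0 |

Every pair satisfies $\mathsf b_k^2<32\mathsf c_k$. The Bernstein polynomials are non-negative and sum to one, so the concavity of the square root gives $\mathsf b<\sqrt{32\mathsf c}$ at $y=\bar y$.

For $\sigma\le0.3$, $\mathsf b$ increases with $y$, so the endpoint $y=0$ is already covered. For $\sigma\ge0.3$ and $y=0$, we have $\mathsf b<26<\sqrt{32\cdot28.8}$.

Thus $\mathcal I>\mathcal J$ everywhere, and $F'''>\mathbb E\,\mathcal J\ge0$. This proves (11).
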